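\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=3cm,top=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\title[The effective cone of the universal abelian variety]{Vanishing orders of Siegel--Jacobi forms and the effective cone of the universal abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\hh}{\mathcal H}
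\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\tp}[1]{{}^t\!#1}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We determine, up to a constant factor, the largest asymptotic order to which a Siegel--Jacobi form of given weight and matrix index can vanish at the boundary, in every degree $g\ge 2$. For weight $k$ and scalar index $m\ge k$ the answer is $k^{2g/(2g+1)}m^{1/(2g+1)}$. It follows that the pseudoeffective cones of the compactified universal abelian variety and of its fibre powers are not polyhedral. We also find the optimal dependence on the Szpiro ratio $\sigma$ in the Lang--Silverman inequality for very general families over complex curves: the N\'eron--Tate height is at least a constant times $\sigma^{-(2g+1)}$ times the Faltings height, and the exponent $2g+1$ cannot be lowered.
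\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A \emph{Siegel--Jacobi form} of degree $g$, weight $k$ and index $m$ is a section of the line bundle $k\lambda+mL$ on the universal principally polarised abelian variety of dimension $g$. Here $\lambda$ is the Hodge line bundle, and $L$ is the restriction of the Poincar\'e bundle to the diagonal. Multiplication by an integer $n$ acts by
\begin{equation}\label{eq:pure}
[n]^*\lambda=\lambda,\qquad [n]^*L=n^2L .
\end{equation}
So we can raise the index of a form at will, while keeping its weight and its order of vanishing at the boundary. We ask how much \emph{additional} vanishing a large index makes possible.

\subsection{The effective cone}

Fix integers $g\ge2$ and $r\ge1$. Let $A_g$ be the moduli space of complex principally polarised abelian varieties of dimension $g$, and let $X\to A_g$ be the moduli space of such varieties with $r$ marked points. Every symmetric $r\times r$ matrix $M$ determines a divisor class $L_M$ on $X$; for $r=1$ we have $L_m=mL$. Allowing the abelian variety to degenerate to a semiabelian variety of torus rank one gives a partial compactification $X'$ of $X$, with a single boundary divisor $D$.

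We write $\cC$ for the closed convex cone generated by the triples $(k,M,b)$ for which there is a non-zero form of weight $k$ and index $M$ vanishing to order at least $b$ along $D$. In other words, $\cC$ is the closure of the cone of effective classes $k\lambda+L_M-bD$ on $X'$. It is described by the threshold
\begin{equation}\label{eq:beta}
\beta(k,M)\coloneqq\sup\{b\in\rr : (k,M,b)\in\cC\}.
\end{equation}
The number $1/\beta(1,0)$ is the minimal slope of an effective divisor on $A_g$. It governs the Kodaira dimension of $A_g$, and its exact value is known only for small $g$; see the survey \cite{gru}. Our subject is the dependence of $\beta$ on $M$.

\subsection{The shape of the cone}

Given a positive definite real matrix $M$, let $\mu_1\ge\dots\ge\mu_r$ be the successive minima of the quadratic form $M$ on $\zz^r$, listed in \emph{decreasing} order. Our main result determines the threshold up to a bounded factor.

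\begin{theorem*} Let $g\ge2$ and $r\ge1$.
\begin{itemize}
\item[(i)] For all $k>0$ and all positive definite $M$ we have
\[
\beta(k,M)\asymp\max_{0\le j\le r}\bigl(k^{2g}\mu_1\cdots\mu_j\bigr)^{1/(2g+j)},
\]
with implied constants depending only on $g$ and $r$.
\item[(ii)] Let $\bar X$ be a normal $\qq$-factorial projective compactification of $X$ on which $D$ appears as a divisor. Then the pseudoeffective cone of $\bar X$ is not polyhedral. The same holds with a full level structure of level at least three.
\end{itemize}
\end{theorem*}

For the universal abelian variety itself, part (i) reads
\[
\beta(k,m)\asymp k^{\frac{2g}{2g+1}}\,m^{\frac1{2g+1}}\qquad(m\ge k).
\]
The two parts are proved as Theorem~\ref{thm:threshold} and Theorem~\ref{thm:nonpoly}.

In degree one, bounds for the vanishing order go back to the Taylor expansions of Eichler--Zagier \cite{ez}. Li--Wang \cite{lw} prove a bound for scalar index that is optimal in a suitable sense, as well as a bound for lattice index; we refer to their paper for the history of that case. In higher degree, Tai \cite{tai} computed the asymptotic dimension of spaces of Siegel--Jacobi forms, and Botero--Burgos Gil--Holmes--de Jong \cite{rings} showed that the rings of such forms with fixed ratio of index to weight are not finitely generated. These results impose no vanishing along $D$, and so they leave the shape of $\cC$ undetermined.

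\subsection{Main tools}

We attach to a form $\phi$ of weight $k$ a non-negative function $v_\phi$ on the real torus $\rr^r/\zz^r$. It records the decay of the Petersson norm of $\phi$ along all degenerations of torus rank one, and its value at the origin is the vanishing order along $D$. In degree one this is the order function of Gritsenko--Skoruppa--Zagier \cite{gsz}. Geometrically it measures vanishing relative to the extension of $L$ for which \eqref{eq:pure} remains true over the boundary; see \cite{yz} and \cite{pure}. Part (i) comes down to the following statement, in which the index no longer appears: \emph{the inequality $v_\phi\ge kt$ can be achieved on a box of volume $V\le 1$ around the origin precisely when $t^gV$ is at most of the order of one.}

To construct forms we count Fourier--Jacobi coefficients, as Tai did for Siegel modular forms. The identity \eqref{eq:pure} makes the count uniform in the index.

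For the converse we study a point at which the Petersson norm is almost maximal. This device is due to Siegel, and was developed further by Poor--Yuen \cite{py}. At such a point, a Schwarz lemma bounds $v_\phi$ in terms of the lengths of the \emph{primitive} vectors in the first cohomology of the abelian variety. Minkowski's theorem provides vectors of the right length, but they need not be primitive. We overcome this by multiplying $\phi$ by pullbacks $[a]^*\psi_a$ of the forms already constructed. This moves the maximum to a point where highly divisible vectors are long, and there a sieve produces a primitive one.

\subsection{An application to heights}

Let $B$ be a smooth projective complex curve. Let $A$ be a principally polarised abelian variety of dimension $g\ge2$ over $\cc(B)$ with semistable reduction, and suppose that its set $S$ of places of bad reduction is non-empty. Write $h(A)$ for the Faltings height and $\sigma=\max\{1,h(A)/\#S\}$ for the Szpiro ratio. The Lang--Silverman inequality bounds the N\'eron--Tate height $\hat h(P)$ of a point with Zariski dense multiples from below by a multiple of $h(A)$.

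For elliptic curves, Hindry--Silverman \cite{hs} obtained such a bound in terms of the Szpiro ratio, and the dependence can be taken to be polynomial \cite{petsche}. In higher dimension, Looper--Yap \cite{ly} prove the inequality with a constant depending on $g$ and the gonality of $B$, and Gao--Gu \cite{gg} give bounds in terms of a generalised Szpiro ratio. We show in Theorems~\ref{thm:height} and \ref{thm:optimal} that
\[
\hat h(P)\gg\sigma^{-(2g+1)}\,h(A)
\]
whenever the family passes through a very general point of the universal abelian variety, and that there are such families with $\sigma\to\infty$ for which the reverse inequality also holds. Unlike the results just quoted, our lower bound does not cover every family. Our examples, however, constrain all families: no inequality $\hat h(P)\gg\sigma^{-e}h(A)$ with a constant independent of $B$ can hold with $e<2g+1$.

\subsection{Overview of the paper}

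Section~\ref{sec:background} recalls Siegel--Jacobi forms and introduces the order function. Forms of large vanishing order are constructed in Section~\ref{sec:construct}, and in Section~\ref{sec:bound} we show that they are optimal. The main theorem is deduced in Section~\ref{sec:cone}. Section~\ref{sec:heights} treats heights.

\medskip
\noindent\textbf{Terminology.} We work over $\cc$. The constants implied by $\ll$, $\gg$ and $\asymp$ depend only on $g$ and $r$, and so does anything called a constant. We write $\ee(x)=\exp(2\pi ix)$ and $Q[a]=\tp aQa$. Inequalities between symmetric matrices refer to positive (semi)definiteness.

\section{Background on Siegel--Jacobi forms}\label{sec:background}

Our references for this section are \cite{ziegler} for Siegel--Jacobi forms, and \cite{klingen} for Siegel modular forms and reduction theory.

\subsection{Fourier expansions}

Let $\hh_g$ be the Siegel upper half space. In this subsection we also allow $g=1$ and $r=0$.

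\begin{definition}
Let $k\in\zz$ and let $M\ge0$ be a half-integral symmetric $r\times r$ matrix. A \emph{form of weight $k$ and index $M$} is a holomorphic function $\phi$ on $\hh_g\times\cc^{g\times r}$ such that
\begin{align*}
\phi\bigl(\gamma\tau,\tp{(c\tau+d)}^{-1}z\bigr)&=\det(c\tau+d)^k\,\ee\bigl(\tr(M\,\tp z(c\tau+d)^{-1}cz)\bigr)\,\phi(\tau,z),\\
\phi(\tau,z+\tau u+u')&=\ee\bigl(-\tr(M(\tau[u]+2\,\tp uz))\bigr)\,\phi(\tau,z)
\end{align*}
for all $\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\Sp_{2g}(\zz)$ and $u,u'\in\zz^{g\times r}$, and whose Fourier expansion has the shape
\[
\phi(\tau,z)=\sum_{\cT\ge0}c(\cT)\,\ee\bigl(\tr(T\tau)+\tr(\tp Rz)\bigr),\qquad
\cT=\begin{pmatrix}T&R/2\\ \tp R/2&M\end{pmatrix}.
\]
The \emph{support} of $\phi$ is the set of $\cT$ with $c(\cT)\ne0$. We call $\phi$ a \emph{cusp form} if its support consists of positive definite matrices. The \emph{vanishing order} $\ord\phi$ is the least value of $T_{11}$ on the support. We write $J^g_{k,M}$ for the space of forms.
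\end{definition}

For $g\ge2$ the condition $\cT\ge0$ is automatic, by the Koecher principle. The Fourier series converges absolutely and locally uniformly. If $a\in\zz^{r\times r'}$ has rank $r'$ and $\phi\neq0$ is a form in $r'$ elliptic variables, then $\phi(\tau,za)$ is a non-zero form of the same weight and vanishing order, and of index $aM\,\tp a$. When $a$ is scalar or diagonal we denote it by $[a]^*\phi$.

Let $1\le s\le g$. Collect the terms of the Fourier series according to the submatrix $N$ of $\cT$ formed by the first $s$ and the last $r$ rows and columns. The resulting \emph{Fourier--Jacobi coefficient} $\phi_N$ lies in $J^{g-s}_{k,N}$, where $J^0_{k,N}=\cc$. Indeed, its transformation laws are among those of $\phi$.

From now on $g\ge2$. We fix a non-zero Siegel cusp form $F$ of degree $g$, and we denote its weight by $k_F$. If $\phi$ has positive definite index, then $F\phi$ is a cusp form.

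\subsection{The Petersson norm}

Write $Y=\im\tau$ and $z=\tau\xi+\zeta$ with $\xi,\zeta\in\rr^{g\times r}$. The \emph{Petersson norm}
\[
\|\phi\|(\tau,z)=(\det Y)^{k/2}\exp\bigl(-2\pi\tr(M\,Y[\xi])\bigr)\,|\phi(\tau,z)|
\]
is invariant under the transformations above, so it is a function on $X$. Put
\[
T_\xi=\cT\left[\begin{pmatrix}1_g\\ \tp\xi\end{pmatrix}\right]=T+\tfrac12(R\,\tp\xi+\xi\,\tp R)+\xi M\,\tp\xi\ \ge0 .
\]
Substituting in the Fourier series gives
\begin{equation}\label{eq:leaf}
\|\phi\|=(\det Y)^{k/2}\,|\phi_{\xi,\zeta}(\tau)|,\qquad
\phi_{\xi,\zeta}(\tau)\coloneqq\sum_\cT c(\cT)\,\ee(\tr(\tp R\zeta))\,\ee(\tr(T_\xi\tau)).
\end{equation}

\begin{lemma}\label{lem:bounded}
For every form $\phi$, the function $\|F\phi\|$ is bounded.
\end{lemma}
\begin{proof}
We may take $\tau$ in Siegel's fundamental domain, where $Y\ge y_*1_g$ for a constant $y_*>0$, and $\xi\in[0,1]^{g\times r}$. As $T_\xi\ge0$, we have $|\phi_{\xi,\zeta}(\tau)|\le\sum|c(\cT)|\exp(-2\pi y_*\tr T_\xi)$. The right hand side is continuous in $\xi$, hence bounded. On the fundamental domain $|F|$ decays faster than any power of $\det Y$.
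\end{proof}

\subsection{The order function}

\begin{definition}
Let $\phi\neq0$ be a form. Its \emph{order function} is
\[
v_\phi(x)=\inf_{c(\cT)\ne0}\cT\left[\begin{pmatrix}e_1\\x\end{pmatrix}\right],\qquad x\in\rr^r,
\]
where $e_1$ is the first standard basis vector of $\zz^g$.
\end{definition}

\begin{lemma}\label{lem:order}
Let $\phi,\psi$ be non-zero forms, and let $M$ be the index of $\phi$.
\begin{itemize}
\item[(i)] The function $v_\phi$ is non-negative and $\zz^r$-periodic, and $v_\phi(0)=\ord\phi$.
\item[(ii)] We have $v_{\phi\psi}\ge v_\phi+v_\psi$, and $v_{[a]^*\phi}(x)=v_\phi(ax)$ for every integer $a\ge1$.
\item[(iii)] If $\ord\phi\ge b$ and $M[x]\le b/4$, then $v_\phi(x)\ge b/4$.
\end{itemize}
\end{lemma}
\begin{proof}
By the second transformation law, the support is stable under $\cT\mapsto\cT\left[\left(\begin{smallmatrix}1&0\\ \tp u&1\end{smallmatrix}\right)\right]$ for $u\in\zz^{g\times r}$. This gives the periodicity, and the rest of (i) and (ii) is read off from the definition. The triangle inequality for the seminorm defined by $\cT\ge0$ gives $\sqrt{v_\phi(x)}\ge\sqrt{v_\phi(0)}-\sqrt{M[x]}$, whence (iii).
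\end{proof}

\begin{definition}
Let $t>0$ and $\delta=(\delta_1,\dots,\delta_r)\in\rr_{>0}^r$. A form $\phi$ has \emph{type $(t,\delta)$} if it is non-zero, its weight $k$ is positive, and $v_\phi(x)\ge kt$ whenever $|x_i|\le\delta_i$ for all $i$. We place no condition on the index. We write
\[
V(\delta)=\prod_{i=1}^r\min\{1,\delta_i\}.
\]
\end{definition}

\section{Forms of large vanishing order}\label{sec:construct}

In this section we construct forms of type $(t,\delta)$ with $t\gg V(\delta)^{-1/g}$. We first need estimates for dimensions that are uniform in the index. We put $d=\dim X=g(g+1)/2+gr$.

\subsection{Dimension estimates}

\begin{lemma}\label{lem:upper_dim}
Let $0\le f\le g$, let $k\ge1$, and let $N$ be a positive definite half-integral matrix of size $s\le g+r$. Then
\[
\dim J^f_{k,N}\ll k^{f(f+1)/2}(\det N)^f .
\]
\end{lemma}
\begin{proof}
We may assume $f\ge1$. A form $\phi\in J^f_{k,N}$ has a theta decomposition $\phi=\sum_\nu G_\nu(\tau)\vartheta_\nu(\tau,z)$, where $\nu$ runs over the $\det(2N)^f$ classes in $\zz^{f\times s}/\zz^{f\times s}2N$. The Fourier exponents $T-\frac14\nu N^{-1}\,\tp\nu$ of $G_\nu$ are positive semidefinite. Put $G=(G_\nu)_\nu$. By the orthogonality of the $\vartheta_\nu$, the mean of $\|\phi\|^2$ over the fibre at $\tau$ equals $\det(4N)^{-f/2}(\det Y)^{k-s/2}|G(\tau)|^2$. Hence
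\begin{equation}\label{eq:unitary}
(\det Y)^{k-s/2}|G(\tau)|^2\quad\text{is invariant under }\Sp_{2f}(\zz).
\end{equation}

Let $\mathcal F$ be Siegel's fundamental domain in $\hh_f$, and choose $y_*>0$ with $Y\ge y_*1_f$ on $\mathcal F$. Let $K$ be the compact set of $\tau$ with $Y=y_*1_f$ and with all entries of $\operatorname{Re}\tau$ in $[0,1]$. For $\tau\in\mathcal F$, the function
\[
w\mapsto G\bigl(\operatorname{Re}\tau+iy_*1_f+w(Y-y_*1_f)\bigr)
\]
is holomorphic and bounded for $\im w\ge0$, because the exponents are semidefinite. By the Phragm\'en--Lindel\"of principle, its norm at $w=i$ is at most its supremum on the real line. Since $|G|$ is periodic in $\operatorname{Re}\tau$, this shows that $\sup_{\mathcal F}|G|\le\sup_K|G|$.

The Cayley transform identifies $\hh_f$ with the open unit ball of a norm on $\cc^{f(f+1)/2}$. Choose closed balls $K_1\subset K_2$ around the origin, of radii $\rho_1<\rho_2<1$, with $K\subset K_1$. Finitely many translates of $\mathcal F$ cover $K_2$. So \eqref{eq:unitary} gives $\sup_{K_2}|G|\le C^k\sup_{K_1}|G|$ for a constant $C$. If $G$ vanishes to order $e$ at the origin, the Schwarz lemma gives $\sup_{K_1}|G|\le(\rho_1/\rho_2)^e\sup_{K_2}|G|$. Thus $e\ll k$ unless $G=0$. It follows that $\phi$ is determined by $O(k^{f(f+1)/2})$ Taylor coefficients of each $G_\nu$.
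\end{proof}

The class $\lambda$ is ample on $A_g$, and $L_{1_r}$ is relatively ample for the projective map $X\to A_g$. We can therefore fix positive integers $k_0,m_0$ and a subspace $W\subset J^g_{k_0,m_01_r}$ that embeds $X$ as a locally closed subvariety of a projective space.

\begin{lemma}\label{lem:lower_dim}
Let $n_1,\dots,n_r$ be positive integers with product $\Pi$. For every sufficiently large integer $\ell$ there is a space of cusp forms of dimension at least $\Pi^{2g}\ell^d/d!$, of one weight $k$ and one index $\diag(m_1,\dots,m_r)$, with
\[
0<k\le2k_0\ell,\qquad m_0n_i^2\ell\le m_i\le2m_0n_i^2\ell .
\]
\end{lemma}
\begin{proof}
Let $W^\ell$ be the span of the products of $\ell$ elements of $W$. As $W$ contains $d+1$ algebraically independent elements, we have $\dim W^\ell\ge\ell^d/d!$. Put $n=\diag(n_1,\dots,n_r)$. The map $[n]\colon X\to X$ has degree $e=\Pi^{2g}$. Choose a basis of $\cc(X)$ over $[n]^*\cc(X)$, and write it as $w_1/w_0,\dots,w_e/w_0$ with all $w_j$ in $W^{\ell_0}$ for some $\ell_0$. Then the sum
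\[
\sum_{j=1}^e F\,w_j\,[n]^*W^\ell
\]
is direct. It consists of cusp forms of weight $k_F+k_0(\ell_0+\ell)$ and index $m_0(\ell_01_r+\ell n^2)$, and $\ell_0$ does not depend on $\ell$.
\end{proof}

\subsection{Counting Fourier--Jacobi coefficients}

\begin{proposition}\label{prop:exist}
Let $n_1,\dots,n_r$ be positive integers with product $\Pi$. There exist $\ell\ge1$ and a non-zero form $\phi$ of weight $k$ and index $\diag(m_1,\dots,m_r)$ with
\[
0<k\ll\ell,\qquad m_i\ll n_i^2\ell,\qquad\ord\phi\gg\Pi^{2/(2g+r)}\,\ell .
\]
\end{proposition}
\begin{proof}
Take the space of Lemma~\ref{lem:lower_dim}, with index $M$, and let $b\ge1$. A form $\phi$ in this space has $\ord\phi\ge b$ as soon as $\phi_N=0$ for all
\[
N=\begin{pmatrix}a&\tp\rho/2\\ \rho/2&M\end{pmatrix}>0,\qquad a<b,\quad\rho\in\zz^r .
\]
Since $\rho_i^2<4bm_i$, there are $O(b^{1+r/2}(\det M)^{1/2})$ such matrices, and each has $\det N\le b\det M$. By Lemma~\ref{lem:upper_dim} the number of linear conditions on $\phi$ is
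\[
\ll b^{g+r/2}(\det M)^{g-1/2}k^{g(g-1)/2}\ll(b/\ell)^{g+r/2}\,\Pi^{2g-1}\ell^d .
\]
This is less than $\Pi^{2g}\ell^d/d!$ when $b/\ell$ is a small enough constant times $\Pi^{2/(2g+r)}$.
\end{proof}

The proposition holds for $r=0$ as well, with $\phi=F$. We will apply it to subsets of the $r$ elliptic variables, regarding the resulting forms as independent of the other variables.

\begin{corollary}\label{cor:box}
There is a constant $0<c_0\le1$ such that for every $\delta\in\rr_{>0}^r$ there exists a form of type $(c_0V(\delta)^{-1/g},\delta)$.
\end{corollary}
\begin{proof}
Let $I\subset\{1,\dots,r\}$ and let $\epsilon_i\in(0,1]$ for $i\in I$. Put $u=\prod_{i\in I}\epsilon_i^{-1/2g}\ge1$ and $n_i=\lceil u/\epsilon_i\rceil$, so that $\prod_{i\in I}n_i\ge u^{2g+\#I}$. Proposition~\ref{prop:exist} gives a form in the variables indexed by $I$ with $k\ll\ell$, with $m_i\ll u^2\epsilon_i^{-2}\ell$, and with $\ord\phi\gg u^2\ell$. By Lemma~\ref{lem:order}(iii) there is a constant $0<\kappa\le1$, which we may take independent of $I$, such that $v_\phi(x)\gg ku^2$ whenever $|x_i|\le\kappa\epsilon_i$ for all $i\in I$.

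Given $\delta$, take $I=\{i:\delta_i\le\kappa\}$ and $\epsilon_i=\delta_i/\kappa$. Then $\prod_{i\in I}\epsilon_i\le\kappa^{-r}V(\delta)$, so $u^2\gg V(\delta)^{-1/g}$.
\end{proof}

\section{Bounding the vanishing order}\label{sec:bound}

We now show that Corollary~\ref{cor:box} is optimal.

\subsection{A Schwarz lemma}

A point $(\tau,z)$ determines the abelian variety $A=\cc^g/(\zz^g+\tau\zz^g)$ and a tuple $P\in A^r$, given by the columns of $z$. The polarisation gives $A$ the flat metric with matrix $Y^{-1}$, of volume one. With the dual norm, $H^1(A,\zz)$ is a Euclidean lattice of rank $2g$ and covolume one. We view its elements as characters $\chi\colon A\to\rr/\zz$, so that $\chi(P)\in\rr^r/\zz^r$.

\begin{lemma}\label{lem:schwarz}
Let $\phi\neq0$ be a form of weight $k>0$ with bounded Petersson norm. There is a point $(A,P)$ of $X$ such that
\[
v_\phi(\chi(P))\le k\,|\chi|^2\qquad\text{for every primitive }\chi\in H^1(A,\zz).
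\]
\end{lemma}
\begin{proof}
Choose a point with $\|\phi\|(A,P)\ge2^{-k/2}\sup\|\phi\|$, and let $\chi$ be primitive. The group $\Sp_{2g}(\zz)$ is transitive on primitive vectors. So we can represent $(A,P)$ by $(\tau,\tau\xi+\zeta)$ in such a way that $\chi$ is the first coordinate of $Y^{-1}\im(\cdot)$. Then $\chi(P)$ is the class of the first row $x$ of $\xi$, and $|\chi|^2=(Y^{-1})_{11}$. Put $y=|\chi|^{-2}$ and $v=v_\phi(x)$.

Let $\tau_w$ be obtained from $\tau$ by adding $w-iy$ to the entry $\tau_{11}$. Then $\tau_w\in\hh_g$ for $\im w>0$, and $\det\im\tau_w=(\im w/y)\det Y$. On the support of $\phi$ we have $(T_\xi)_{11}\ge v$. By \eqref{eq:leaf}, the holomorphic function $\ee(-vw)\,\phi_{\xi,\zeta}(\tau_w)$ is therefore bounded for $\im w\ge y/2$. The Phragm\'en--Lindel\"of principle bounds its value at $w=iy$ by its supremum on the line $\im w=y/2$. In terms of Petersson norms this says that
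\[
\|\phi\|(A,P)\le2^{k/2}e^{-\pi vy}\sup\|\phi\| .
\]
By our choice of $(A,P)$ we get $\pi vy\le k\log2$, so $v\le k|\chi|^2$.
\end{proof}

\subsection{Finding a primitive vector}

For the rest of this section we put $n=2g+r$ and $\eta=3/(2n)$.

\begin{lemma}\label{lem:sieve}
For every $0<\epsilon\le1$ there is a number $R=R(n,\epsilon)\ge1$ with the following property. Let $\Lambda\subset\rr^n$ be a lattice of covolume one and let $\pi\colon\Lambda\to\zz^{2g}$ be a surjective homomorphism. Suppose that for every integer $a\ge1$, every non-zero $w\in\Lambda$ with $\pi(w)\in a\zz^{2g}$ satisfies
\[
|w|\ge\min\{\epsilon a^\eta,2R\}.
\]
Then there is a $w\in\Lambda$ with $|w|\le R$ such that $\pi(w)$ is primitive.
\end{lemma}
\begin{proof}
The case $a=1$ shows that the minimum of $\Lambda$ is at least $\epsilon$. By Minkowski's second theorem, the covering radius of $\Lambda$ is at most some $\Delta=\Delta(n,\epsilon)$. Let $\omega$ be the volume of the unit ball. For $R>\Delta$, the ball of radius $R$ contains at least $\omega(R-\Delta)^n$ points of $\Lambda$. We count how many of them lie in $\Lambda_p=\pi^{-1}(p\zz^{2g})$ for some prime $p$.

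Choose $p_0\ge2$ with $(3/\epsilon)^n\sum_{p>p_0}p^{-3/2}<\omega/4$. The lattice $\Lambda_p$ has covolume $p^{2g}$ and covering radius at most $p\Delta$. As $\sum_pp^{-2g}<1/4$, the primes $p\le p_0$ account for at most $\omega(R+p_0\Delta)^n/4$ points, the origin included.

Let $p>p_0$, and suppose that $\Lambda_p$ has a non-zero point in the ball. Then $\epsilon p^\eta\le R$, and the points of $\Lambda_p$ are at mutual distance at least $\epsilon p^\eta$. So the ball contains at most $(3R/(\epsilon p^\eta))^n=(3R/\epsilon)^np^{-3/2}$ of them. These primes thus account for at most $\omega R^n/4$ further points. It suffices to choose $R$ so large that $4(R-\Delta)^n>(R+p_0\Delta)^n+R^n$.
\end{proof}

\subsection{Moving the maximum}

\begin{theorem}\label{thm:box}
If there is a form of type $(t,\delta)$, then $t\ll V(\delta)^{-1/g}$.
\end{theorem}
\begin{proof}
Let $\phi$ have type $(t,\delta)$. We may assume that all $\delta_i\le1$. Put $\epsilon=\sqrt{c_0/20}$, with $c_0$ as in Corollary~\ref{cor:box}, and let $R=R(n,\epsilon)$. Put
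\[
\delta'=\delta/(2R),\qquad u=V(\delta')^{-1/2g}.
\]
As $V(a^\eta\delta')\le a^{\eta r}V(\delta')$, Corollary~\ref{cor:box} provides for each integer $a\ge1$ a form $\psi_a$ of type $(c_0u^2a^{-\eta r/g},\,a^\eta\delta')$.

Choose $a_0$ such that $a^2/(3k_Fu^2)\ge a^{2\eta}$ for all $a>a_0$. Since $g\ge2$ we have $\eta n/g-2\le-5/4$, and $\sum_aa^{-5/4}\le5$. Hence there are rational numbers
\[
\theta_a\ge\tfrac1{20}\,a^{\eta n/g-2}\quad(1\le a\le a_0),\qquad\text{with}\quad\sum_a\theta_a\le\tfrac13 .
\]
Let $\Phi$ be a product of positive powers of $\phi$, of $F$, and of the forms $[a]^*\psi_a$ for $a\le a_0$. We choose the exponents so that $\phi$ contributes one third of the weight $k_\Phi$ of $\Phi$, and $[a]^*\psi_a$ contributes the proportion $\theta_a$. Then $F$ contributes at least one third. By Lemma~\ref{lem:bounded} we can apply Lemma~\ref{lem:schwarz} to $\Phi$; let $(A,P)$ be the resulting point. Using Lemma~\ref{lem:order} and $v_F\ge1$, we find for every primitive $\chi\in H^1(A,\zz)$ that:
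\begin{itemize}
\item[(a)] $|\chi|^2\ge1/(3k_F)$;
\item[(b)] if $a\le a_0$ and $a\chi(P)$ has a representative $x$ with all $|x_i|\le a^\eta\delta_i'$, then $|\chi|^2\ge\theta_ac_0u^2a^{-\eta r/g}\ge\epsilon^2u^2a^{2\eta-2}$;
\item[(c)] if $\chi(P)$ has a representative $x$ with all $|x_i|\le\delta_i$, then $|\chi|^2\ge t/3$.
\end{itemize}

Consider the lattice
\[
\Lambda=\left\{\left(\frac\chi u,\frac{x_1}{\delta_1'},\dots,\frac{x_r}{\delta_r'}\right):\chi\in H^1(A,\zz),\ x\in\rr^r,\ x\equiv\chi(P)\bmod\zz^r\right\}
\]
in $H^1(A,\rr)\oplus\rr^r$. Its covolume is $u^{-2g}V(\delta')^{-1}=1$. Let $\pi\colon\Lambda\to H^1(A,\zz)$ send such a vector to $\chi$. We check the hypothesis of Lemma~\ref{lem:sieve} for a non-zero $w\in\Lambda$.

If $\pi(w)=0$, then $x$ is a non-zero integer vector, so $|w|\ge2R$. Otherwise write $\pi(w)=a\chi$ with $\chi$ primitive and $a\ge1$. It is enough to prove $|w|\ge\epsilon a^\eta$ for this $a$, since any integer dividing $\pi(w)$ divides $a$. For $a>a_0$ this follows from (a) and $|w|\ge a|\chi|/u$. For $a\le a_0$ we may assume $|w|\le a^\eta$. Then (b) applies, and again $|w|\ge a|\chi|/u\ge\epsilon a^\eta$.

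Lemma~\ref{lem:sieve} now yields a primitive $\chi$ with $|\chi|\le Ru$, and a representative $x$ of $\chi(P)$ with $|x_i|\le R\delta_i'\le\delta_i$. By (c),
\[
t\le3R^2u^2=3R^2(2R)^{r/g}\,V(\delta)^{-1/g}.\qedhere
\]
\end{proof}

\section{The effective cone}\label{sec:cone}

\subsection{The threshold}

Let $\Sigma$ be the set of triples $(k,M,b)$ for which there is a non-zero form of weight $k$ and index $M$ with vanishing order at least $b$. It is closed under addition, so $\cC$ is the closure of $\bigcup_{\ell\ge1}\ell^{-1}\Sigma$.

\begin{lemma}\label{lem:monotone}
On the set of $(k,M)$ with $k\ge0$ and $M\ge0$, the function $\beta$ is positively homogeneous, non-decreasing in $k$ and in $M$, and invariant under $\GL_r(\zz)$.
\end{lemma}
\begin{proof}
Only the monotonicity needs an argument. The form $F$ shows that $(1,0,0)\in\cC$. Fix a non-zero form in one elliptic variable, of weight $k$ and index $m>0$. For $0\neq a\in\zz^r$, pulling it back along $z\mapsto nza$ shows that $(k,n^2m\,a\,\tp a,0)\in\Sigma$. Dividing by $n^2m$ and letting $n\to\infty$ gives $(0,a\,\tp a,0)\in\cC$. Hence $(0,M,0)\in\cC$ for all $M\ge0$.
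\end{proof}

\begin{theorem}\label{thm:threshold}
Let $k>0$, and let $M>0$ have successive minima $\mu_1\ge\dots\ge\mu_r$. Put $B_j=(k^{2g}\mu_1\cdots\mu_j)^{1/(2g+j)}$. Then $\beta(k,M)\asymp\max_{0\le j\le r}B_j$.
\end{theorem}
\begin{proof}
By Minkowski reduction, $M$ is $\GL_r(\zz)$-equivalent to a matrix lying between two constant multiples of $\diag(\mu_1,\dots,\mu_r)$. By Lemma~\ref{lem:monotone} we may assume that $M$ is this diagonal matrix and that $k=1$.

For the lower bound, choose $j$ with $B_j$ maximal. If $j\ge1$, then $B_j^{2g+j}=B_{j-1}^{2g+j-1}\mu_j$ gives $\mu_j\ge B_j\ge B_0=1$. Apply Proposition~\ref{prop:exist} to the first $j$ variables, with $n_i=\lfloor\sqrt{\mu_i}\rfloor$. We obtain a form of weight $\ll\ell$, of index at most a constant times $\ell M$, and of vanishing order $\gg\ell B_j$. Lemma~\ref{lem:monotone} gives $\beta(1,M)\gg B_j$.

For the upper bound, let $(1,M,b)\in\cC$ with $b>0$. For some $\ell$ there is a non-zero form with weight in $(0,2\ell]$, index at most $2\ell M$, and vanishing order at least $\ell b/2$. By Lemma~\ref{lem:order}(iii) it has type $(b/16,\delta)$, where $\delta_i=\sqrt{b/(16r\mu_i)}$. The indices with $\delta_i<1$ form an initial segment $\{1,\dots,j\}$. Theorem~\ref{thm:box} gives
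\[
b^g\prod_{i=1}^j\sqrt{b/\mu_i}\ll1,
\]
that is, $b\ll B_j$.
\end{proof}

\subsection{Projective compactifications}\label{sec:compact}

Let $\Gamma$ be $\Sp_{2g}(\zz)$ or a principal congruence subgroup of level $N\ge3$, and let $X_\Gamma\subset X_\Gamma'$ be the corresponding covers of $X\subset X'$. At level $N\geq 3$, the space $X'_\Gamma$ is the $r$-th fibre power of the universal semiabelian scheme over the locus of torus rank at most one. Its boundary components are permuted transitively by $\Sp_{2g}(\zz)$. Along one of them, local coordinates are given by $\ee(\tau_{11}/N)$, the other entries of $\tau$, and $z$. The space $X'$ is the quotient by $\Sp_{2g}(\zz/N\zz)$.

We write $D$ for the $\qq$-divisor given in these coordinates by $\ee(\tau_{11})=0$ and its translates. We extend $k\lambda+L_M$ over $D$ by declaring a section to be regular when it is holomorphic in these coordinates.

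We call $\bar X$ a \emph{good compactification} of $X_\Gamma$ if it is normal, $\qq$-factorial and projective, and the birational map $X'_\Gamma\dashrightarrow\bar X$ is an isomorphism at the generic points of $D$. The smooth projective toroidal compactifications that contain the universal semiabelian scheme \cite[Chapter~VI]{fc} are examples. Let $E_1,\dots,E_s$ be the boundary prime divisors of $\bar X$ not contained in $D$. We extend $k\lambda+L_M$ over them in any way that is $\qq$-linear in $(k,M)$.

\begin{lemma}\label{lem:geometric}
Let $\bar X$ be a good compactification. Let $\cC'$ be the cone of triples $(k,M,b)$ such that $k\lambda+L_M-bD+\sum_ic_iE_i$ is pseudoeffective for some real numbers $c_i$. Then the closure of $\cC'$ is $\cC$.
\end{lemma}
\begin{proof}
A form defines a rational section on $\bar X$ with poles only along the $E_i$. Hence $\Sigma\subset\cC'$. For the same reason, the space $W$ shows that $H_0=k_0\lambda+L_{m_01_r}+c\sum_iE_i$ is big for large $c$.

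Conversely, take a pseudoeffective class as in the statement. Add a small positive multiple of $H_0$, and perturb the coefficients to make them rational. The result is a big $\qq$-divisor, whose triple $(k',M',b')$ is as close to $(k,M,b)$ as we wish. Some multiple of it has a non-zero section. This section is a holomorphic function on $\hh_g\times\cc^{g\times r}$ that obeys the transformation laws for $\Gamma$. The product of its translates under $\Gamma\backslash\Sp_{2g}(\zz)$ is a form, by the Koecher principle. It shows that a positive multiple of $(k',M',b')$ lies in $\Sigma$. Thus $\cC'\subset\cC$.
\end{proof}

\begin{theorem}\label{thm:nonpoly}
The pseudoeffective cone of a good compactification is not polyhedral.
\end{theorem}
\begin{proof}
Linear images and preimages of polyhedral cones are polyhedral. So if the pseudoeffective cone were polyhedral, then $\cC'$ would be polyhedral, and hence equal to $\cC$. The function $m\mapsto\beta(1,m1_r)$ would then be affine for large $m$. But by Theorem~\ref{thm:threshold} it grows like $m^{r/(2g+r)}$.
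\end{proof}

\begin{example}
Take $r=1$ and intersect $\cC$ with the plane $m=1$. We obtain a convex region in the $(k,b)$-plane, with the class $L$ at the origin. Near the origin, its upper boundary satisfies $b\asymp k^{2g/(2g+1)}$. For the universal abelian surface the exponent is $4/5$. In particular, infinitely many extremal rays of $\cC$ accumulate at the ray spanned by $L$.
\end{example}

\section{The N\'eron--Tate height of a point}\label{sec:heights}

In this last section $r=1$, so that $d=g(g+1)/2+g$. By a \emph{family} we mean a connected smooth projective curve $B$, a principally polarised abelian variety $A$ of dimension $g$ over $\cc(B)$ with semistable reduction, and a point $P\in A(\cc(B))$. We assume that the set $S\subset B$ of places of bad reduction is non-empty. A family gives a moduli map $B\setminus S\to X$. We write $h(A)$ for the degree of the Hodge line bundle of the N\'eron model, and $\hat h(P)$ for the N\'eron--Tate height with respect to $L$. We put $\sigma=\max\{1,h(A)/\#S\}$.

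\subsection{Degenerations}

Let $\psi$ be a non-zero rational section of the pullback of $k\lambda+mL$ to $B$, and let $t$ be a local coordinate at $w\in B$. Then $\log\|\psi\|=(o_w(\psi)+o(1))\log|t|$ for a rational number $o_w(\psi)$, and
\begin{equation}\label{eq:degree}
\sum_{w\in B}o_w(\psi)=k\,h(A)+m\,\hat h(P).
\end{equation}
This holds because the Petersson norm singles out the Hodge line bundle of the N\'eron model as extension of $\lambda$, and the pure extension of $L$; see \cite{hdj} and \cite[Section~9.3]{pure}.

\begin{definition}
A \emph{degeneration datum} of rank $s$, where $1\le s\le g$, is a pair $(Q,x)$ consisting of a Minkowski reduced positive definite integral $s\times s$ matrix $Q$ and a vector $x\in[0,1)^s$ with $Qx\in\zz^s$. For a form $\phi\neq0$ of index $m$ we put
\[
\ord_{Q,x}\phi=\min\bigl\{\tr(QT)+\tp\rho\,Qx+mQ[x]\bigr\}.
\]
Here the minimum is over the matrices $N=\left(\begin{smallmatrix}T&\rho/2\\ \tp\rho/2&m\end{smallmatrix}\right)$ of size $s+1$ with $\phi_N\neq0$.
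\end{definition}

This order is non-negative and superadditive under products. For $m>0$, the expression in braces equals
\begin{equation}\label{eq:square}
\tr(QT')+m\,Q\Bigl[x+\frac\rho{2m}\Bigr],\qquad T'=T-\frac{\rho\,\tp\rho}{4m}.
\end{equation}

\begin{lemma}\label{lem:local}
Given a family and $w\in S$, there is a degeneration datum $(Q,x)$ such that $o_w(\phi)\ge\ord_{Q,x}\phi$ for every form $\phi$ that does not vanish identically on the family.
\end{lemma}
\begin{proof}
Let $s$ be the torus rank at $w$. By the uniformisation of semistable abelian varieties \cite[Chapter~III]{fc}, we can choose a symplectic basis and a lift of $P$ such that near $w$
\[
\tau=\frac{\log t}{2\pi i}\begin{pmatrix}Q&0\\0&0\end{pmatrix}+\tau_0(t),\qquad z=\frac{\log t}{2\pi i}\begin{pmatrix}Qx\\0\end{pmatrix}+z_0(t).
\]
Here $(Q,x)$ is a degeneration datum, $\tau_0$ and $z_0$ are holomorphic at $t=0$, and the lower right block of $\tau_0(0)$ lies in $\hh_{g-s}$. Substituting in the absolutely convergent Fourier series gives $|\phi(\tau,z)|=O(|t|^{\ord_{Q,x}\phi-mQ[x]})$ as $t\to0$. Moreover $\det Y$ grows like a power of $-\log|t|$, and $2\pi Y[\xi]=-Q[x]\log|t|+O(1)$. The lemma follows from the definition of $\|\phi\|$.
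\end{proof}

\subsection{The lower bound}

We strengthen Proposition~\ref{prop:exist} by imposing vanishing along all degenerations at once. Up to a constant, this costs no additional index.

\begin{proposition}\label{prop:all}
For every integer $b\ge1$ there exist $\ell\ge1$ and a non-zero form $\phi_b$ of weight $\ll\ell$ and index $\ll b^{2g+1}\ell$, such that $\ord_{Q,x}\phi_b\ge b\ell$ for every degeneration datum $(Q,x)$.
\end{proposition}
\begin{proof}
A positive definite half-integral matrix $T$ of size $s$ has $\det(2T)\ge1$. By the inequality of arithmetic and geometric means, $\ord_{Q,x}F\ge\frac12(\det Q)^{1/s}$. So a factor $F^\ell$ takes care of all data with $\det Q>(2b)^s$. Finitely many data remain.

Let $n\ge1$, and take the space of cusp forms from Lemma~\ref{lem:lower_dim}. Its weight is $\ll\ell$, its index is $m\asymp n^2\ell$, and its dimension is at least $n^{2g}\ell^d/d!$. For each remaining datum $(Q,x)$ of rank $s$, we require $\phi_N=0$ for all $N>0$ at which \eqref{eq:square} is less than $b\ell$.

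We take $\ell$ so large, in terms of $b$ and $n$, that lattice point counts are bounded by constant multiples of volumes. The number of choices for $\rho$ is then $\ll(mb\ell)^{s/2}(\det Q)^{-1/2}$. For each $\rho$, the number of choices for $T$ is $\ll(b\ell)^{s(s+1)/2}(\det Q)^{-(s+1)/2}$. Furthermore $\det N=m\det T'\le m(b\ell)^s/\det Q$, so Lemma~\ref{lem:upper_dim} gives
\[
\dim J^{g-s}_{k,N}\ll\ell^{(g-s)(g-s+1)/2}\bigl(m(b\ell)^s/\det Q\bigr)^{g-s}.
\]
Finally, for each $Q$ there are $\det Q$ choices of $x$. Multiplying these estimates, the total number of linear conditions is
\begin{equation}\label{eq:conditions}
\ll n^{2g}\ell^d\sum_{s=1}^g\Bigl(\frac{b^{2g+2-s}}{n^2}\Bigr)^{s/2}Z_s,\qquad Z_s=\sum_{\det Q\le(2b)^s}(\det Q)^{s/2-g}.
\end{equation}
By Minkowski's reduction theory, there are $O(y^{(s+1)/2})$ reduced integral matrices of size $s$ with determinant at most $y$. Hence $Z_s\ll1$ for $s<g$, and $Z_g\ll b^{g/2}$. As $g+3\le2g+1$, the term with index $s$ in \eqref{eq:conditions} is $\ll(b^{2g+1}/n^2)^{s/2}$ for every $s$.

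Take $n=\lceil(Kb^{2g+1})^{1/2}\rceil$ with $K$ a large constant. Then there are fewer than $n^{2g}\ell^d/d!$ conditions, so they have a solution $\phi\ne0$. We put $\phi_b=F^\ell\phi$.
\end{proof}

Fix such a form for each $b$. We call a family \emph{very general} if none of the countably many forms $\phi_b$ vanishes identically on it.

\begin{theorem}\label{thm:height}
Every very general family satisfies
\[
\hat h(P)\gg\sigma^{-2g}\,\#S\ge\sigma^{-(2g+1)}\,h(A).
\]
\end{theorem}
\begin{proof}
We have $o_w(\phi_b)\ge0$ for $w\notin S$, and $o_w(\phi_b)\ge b\ell$ for $w\in S$ by Lemma~\ref{lem:local}. By \eqref{eq:degree} there is a constant $C\ge1$ such that
\[
b\,\#S\le C\bigl(h(A)+b^{2g+1}\hat h(P)\bigr)\qquad\text{for all integers }b\ge1.
\]
For $b=\lceil2C\sigma\rceil$ the term $Ch(A)$ is at most half of the left hand side. So $\hat h(P)\ge b^{-2g}\#S/(2C)$.
\end{proof}

\subsection{Optimality of the exponent}

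We turn the upper bound for $\beta$ into the existence of curves. For this we use the following description of the derivative of the volume.

\begin{theorem}[{Boucksom--Favre--Jonsson \cite[Theorems~A, B and Corollary~C]{bfj}; see also \cite[Theorem~2.13]{elmnp}}]\label{thm:bfj}
Let $\bar X$ be a smooth projective variety of dimension $d$. The volume is of class $C^1$ on the big cone. Let $\alpha$ be a big $\qq$-divisor, and let $f_\ell\colon\bar X_\ell\to\bar X$ be a resolution of the linear system $|\ell\alpha|$, with free part $\Xi_\ell$. For every divisor $\gamma$ we have
\[
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\vol(\alpha+t\gamma)=d\,\lim_\ell\frac{\Xi_\ell^{d-1}\cdot f_\ell^*\gamma}{\ell^{d-1}},
\]
where $\ell$ runs through the factorials. If $\gamma$ is prime, the same holds with $f_\ell^*\gamma$ replaced by the strict transform of $\gamma$.
\end{theorem}

\begin{theorem}\label{thm:optimal}
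There are very general families with arbitrarily large Szpiro ratio $\sigma$ for which
\[
\hat h(P)\ll\sigma^{-(2g+1)}\,h(A).
\]
\end{theorem}
\begin{proof}
We work at level three. Let $n\ge1$, and put $m=m_0n^2$ and $u=n^{2/(2g+1)}$. By Theorem~\ref{thm:threshold} we have $\beta(k_0,m)\ll u$.

By \cite[Section~5]{rings}, the bundle $k_0\lambda+mL$ extends to a $\qq$-line bundle $H$ on a smooth projective compactification $\bar X$ of $X_\Gamma$, in such a way that the Petersson norm extends to a plurisubharmonic singular metric. After blowing up in the boundary we may assume that $\bar X$ is good. Near a general point of $D$, the local generator described in Section~\ref{sec:compact} has norm bounded away from zero. So we may take $H$ to be that extension along $D$. The metric stays plurisubharmonic, since plurisubharmonic functions extend across divisors when they are bounded above, and always extend across codimension two. We may also add a large multiple of $\sum_iE_i$ to $H$. The forms in $[n]^*W$ then show that $H$ is big.

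Local generators of $H$ have norm locally bounded away from zero. By \eqref{eq:degree}, every family given by a map $B\to\bar X$ therefore satisfies
\begin{equation}\label{eq:H}
k_0\,h(A)+m\,\hat h(P)\le H\cdot B .
\end{equation}

Put $\varphi(b)=\vol(H-bD)$, and let $b^*>0$ be the supremum of the $b$ with $\varphi(b)>0$. Lemma~\ref{lem:geometric} gives $b^*\le\beta(k_0,m)\ll u$. By the mean value theorem there is a rational $b\in(0,b^*)$ with $-\varphi'(b)>\varphi(0)/(2b^*)$. Put $\alpha=H-bD$. The derivative of the volume at $\alpha$ equals $-\varphi'(b)$ in the direction $D$, and equals $d\varphi(b)\le d\varphi(0)$ in the direction $\alpha$. In the direction $H=\alpha+bD$ it is thus at most $(2d+1)b^*$ times $-\varphi'(b)$. By Theorem~\ref{thm:bfj} there is an $\ell$ such that $\Xi_\ell$ is big, $\Xi_\ell^{d-1}\cdot\widetilde D>0$, and
\begin{equation}\label{eq:ratio}
\Xi_\ell^{d-1}\cdot f_\ell^*H\le(2d+2)\,b^*\;\Xi_\ell^{d-1}\cdot\widetilde D ,
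\end{equation}
where $\widetilde D$ is the strict transform of $D$.

Let $B$ be the intersection of $d-1$ very general members of $|\Xi_\ell|$. By Bertini's theorem, $B$ is a smooth connected curve that meets the support of $\widetilde D$ transversally, at points where $\bar X_\ell$ is isomorphic to $X'_\Gamma$. The family over $B$ is semistable because of the level structure, and it is very general. It has bad reduction at each point of $B\cap\widetilde D$. As the components of $D$ have multiplicity three, we get $\widetilde D\cdot B\le3\,\#S$. Now \eqref{eq:H} and \eqref{eq:ratio} give
\[
h(A)+u^{2g+1}\,\hat h(P)\ll u\,\#S .
\]
Hence $\sigma\ll u$ and $\hat h(P)\ll u^{-2g}\,\#S$. Comparison with Theorem~\ref{thm:height} shows that $\sigma\gg u$. For large $n$ we conclude that $\sigma=h(A)/\#S\asymp u$, and that $\hat h(P)\ll\sigma^{-(2g+1)}h(A)$.
\end{proof}

\begin{remark}
The curves $B$ in this proof can be chosen outside any given countable union of proper subvarieties. We may therefore take $A$ to be geometrically simple. It is not isotrivial, since it has a place of bad semistable reduction, and $P$ has infinite order by Theorem~\ref{thm:height}. So the multiples of $P$ are Zariski dense, and these families satisfy the hypotheses of the Lang--Silverman inequality.
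\end{remark}

\end{document}
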